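\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{remark*}{Remark}
\newtheorem*{theorem*}{Theorem}
\def\e{\varepsilon}
\def\LL{\mathcal L}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[The closing lemma in H\"older classes]{On the failure of the closing lemma for flows in H\"older classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $C^r$ closing lemma for vector fields is false for every non-integer $r>1$. There are counterexamples on the torus, and on every closed manifold that admits a flow with a nontrivially recurrent point.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{The results}
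This article is about the closing problem for flows on closed manifolds. A point is \emph{nontrivially recurrent} for a vector field if it belongs to its own $\omega$-limit set and is neither a zero nor periodic. The $C^r$ closing lemma is the statement that such a point can be made periodic by a perturbation which is arbitrarily small in the $C^r$ topology. Pugh proved it for $r=1$.

\begin{theorem*}[\cite{Pu1}]
Let $p$ be a nontrivially recurrent point of a $C^1$ vector field $X$ on a closed manifold. Every $C^1$ neighborhood of $X$ contains a vector field with a closed orbit through $p$.
\end{theorem*}

The case $r>1$ is an old problem, see the survey \cite{AnZh}; its version for diffeomorphisms is the tenth problem of Smale \cite{Sm}. To our knowledge it has not been decided for any $r>1$, even for $r=1+\alpha$ with $\alpha$ small and even on the torus. We give a negative answer for all non-integer $r$. As usual, $C^r$ then means $C^{k,\alpha}$, where $r=k+\alpha$ and $0<\alpha<1$. We also allow $\alpha=1$.

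\begin{theorem}\label{surfaces}
Let $k\ge1$ be an integer and $0<\alpha\le1$. Let $M$ be the torus, or any closed connected surface other than the sphere, the projective plane and the Klein bottle. There exist a $C^{k,\alpha}$ vector field $X$ on $M$, of class $C^\infty$ outside one point, a nontrivially recurrent point $p$ of $X$, a neighborhood $U$ of $p$ and $\delta>0$ with the following property. If $\|Y-X\|_{k,\alpha}\le\delta$, then no closed orbit of $Y$ meets $U$.
\end{theorem}

The example can be carried to all higher dimensions.

\begin{theorem}\label{higher}
Let $k\ge1$ and $0<\alpha\le1$. On every closed manifold of dimension at least $3$ there is a $C^{k,\alpha}$ vector field $X$ with a nontrivially recurrent point $p$ and a neighborhood $U$ of $p$, such that no vector field sufficiently $C^{k,\alpha}$-close to $X$ has a closed orbit meeting $U$.
\end{theorem}

Flows on the circle and on the three excluded surfaces have no nontrivially recurrent points (see \cite{Ma} for the Klein bottle), so the list of manifolds is complete.

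\begin{remark*}
We do not settle the problem for integer $r\ge2$, for $r=\infty$, or for diffeomorphisms. Our field $X$ is not a $C^{k,\alpha}$ limit of smooth fields, and the proof needs this. In the integer topologies, the case $\alpha=1$ gives only the following: for every $k\ge1$ there is a $C^{k,1}$ field with a nontrivially recurrent point that cannot be closed by adding a $C^{k+1}$-small field.
\end{remark*}

Our argument has a loose parallel in the work of Nogueira \cite{No} and of Skripchenko and Troubetzkoy \cite{SkTr} on interval exchanges with flips. There Rauzy induction has a \emph{hole}, and distortion estimates that are uniform along the induction show that the hole is hard to avoid at every stage. In those papers periodic orbits appear when the induction falls into the hole. Here the roles are reversed. Our hole is made of sinks, placed at all scales near one zero of $X$, and a closed orbit must avoid it. A uniform distortion estimate then shows that the closed orbit can be induced indefinitely. This is impossible, since each stage shortens it.

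The article proceeds as follows. Section \ref{Def} fixes notation and compares our theorems with earlier work. In Section \ref{Rauzy} we turn the Rauzy towers of the golden rotation into a thin Cantor set and introduce the linearized induction. In Section \ref{Field} we construct $X$ and describe how orbits of a nearby field pass close to the distinguished zero. Section \ref{Distortion} contains the distortion estimates. Both theorems are proved in Section \ref{Proofs}.

\section{Definitions and known results}\label{Def}
\subsection{Notation}
We write $[f]_\alpha=\sup|f(x)-f(y)|/|x-y|^\alpha$ and $\|f\|_{k,\alpha}=\|f\|_{C^k}+[D^kf]_\alpha$. On a closed manifold this norm is computed in a finite atlas, and the topology does not depend on the atlas. For a function on a finite union of intervals, the seminorm is taken on each interval separately. The closed $d$-neighborhood of $A\subset\mathbb R$ is denoted by $A^d$. Throughout, $k$ and $\alpha$ are fixed and $r=k+\alpha$.

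\subsection{The closing problem}
Positive results beyond $C^1$ require additional hypotheses. Gutierrez proved $C^r$ closing on the torus when the rotation number is not of bounded type \cite{Gu1}, and an analogue in higher genus \cite{Gu3}. Lloyd \cite{Ll} treated flows on the torus under conditions on their singularities. The $C^\infty$ closing lemma holds for Reeb flows in dimension three (Irie \cite{Ir}) and for Hamiltonian diffeomorphisms of surfaces (Asaoka and Irie \cite{AsIr}).

The known negative results concern variants of the problem. Pugh \cite{Pu2} showed that two recurrences cannot always be closed at the same time in the $C^2$ topology. Herman \cite{He} gave a counterexample in which only Hamiltonian perturbations are allowed. Carroll \cite{Ca} constructed a flow on the torus that cannot be closed by twisting along a closed transversal.

The closest result is due to Gutierrez \cite{Gu2}: the $C^2$ closing lemma fails on the punctured torus in the Whitney topology. The idea of combining a rotation of bounded type with obstacles that accumulate at one point comes from \cite{Gu2} and \cite{Ca}. However, a Whitney neighborhood can force perturbations to decay at the puncture at any prescribed rate. On a closed surface a perturbation need not vanish at that point, and it can destroy all but finitely many of the obstacles. We deal with this by the gates of Section \ref{gates}, which use such a perturbation to stop the flow. Modifying a flow inside a box in order to trap orbits goes back to Wilson \cite{Wi}.

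\section{Rauzy induction}\label{Rauzy}
\subsection{The towers}
Let $\vartheta=(\sqrt5-1)/2$, and let $R$ be the exchange of the intervals $I_a=[0,\vartheta)$ and $I_b=[\vartheta,1)$. It is a minimal rotation. Two steps of Rauzy induction \cite{Ra} replace the lengths $(\vartheta,\vartheta^2)$ by $(\vartheta^3,\vartheta^4)$. So the first return map to $[0,\vartheta^{2m})$ is $R$ scaled by $\vartheta^{2m}$.

For $e\in\{a,b\}$ let $N_e$ be the return time of $\vartheta^{2m}I_e$, and put $N=\max N_e$. The intervals $R^i(\vartheta^{2m}I_e)$, $0\le i<N_e$, are the \emph{floors} $(e,i)$ of the tower $e$. The floors partition $[0,1)$, and the floor $(e,i)$ lies in one interval $I_{e_i}$, $e_i\in\{a,b\}$. The two bottom floors are the leftmost floors in $I_a$, and the two top floors are the leftmost floors in $I_b$. The matrix
$$B_{ef}=\#\{i: e_i=f\}$$
of the induction is positive and unimodular. Hence one of its eigenvalues has modulus greater than $1$ and the other has modulus less than $1$.

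Call a floor \emph{left} or \emph{right} according to the half of $I_{e_i}$ that contains its left endpoint. By minimality we can fix $m$ so large that, for each $e$, the tower $e$ contains five left floors in $I_e$ and, above all of them, five right floors in $I_e$, all with $0<i<N_e-1$. We choose ten such floors in each tower and call them \emph{test floors}.

\subsection{Thin towers}
Let $J_a=[0,1]$ and $J_b=[3,4]$. Let $\hat J_e=J_e+[-\frac12,\frac12]$ and $\hat J=\hat J_a\cup\hat J_b$. Define $F(y)=y+3$ for $y<2$ and $F(y)=y-3$ for $y>2$, so that $F$ exchanges $J_a$ and $J_b$.

We replace the floor $(e,i)$ by a short closed interval $D_{e,i}\subset J_{e_i}$ of length $s_{e,i}$. Let $\varphi_{e,i}$ be the increasing affine map with $\varphi_{e,i}(J_e)=D_{e,i}$, and let $\hat D_{e,i}=\varphi_{e,i}(\hat J_e)$. We require the $\hat D_{e,i}$ to be disjoint and ordered in the same way as the floors. We also require, for some $\e,s>0$:
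\begin{itemize}
\item[(D1)] $D_{e,0}=\e J_e$ and $F(D_{e,N_e-1})=\e F(J_e)$.
\item[(D2)] $s_{e,i}=s$ for test floors and $s_{e,i}=\e$ for the others, where
$$\e\le\tfrac1{100},\qquad N(2\e)^\alpha\le\tfrac12,\qquad s\le\tfrac{\e}{100N}.$$
\item[(D3)] For a left (right) floor, $D_{e,i}$ lies within $\frac1{100}$ of the left (right) endpoint of $J_{e_i}$.
\item[(D4)] Between any two of the $D_{e,i}$ there is a gap of $\bigcup D_{e,i}$ whose length is at least half the length of their convex hull.
\item[(D5)] The intervals $\hat D_{e,i}$ with $i>0$ and $F(\hat D_{e,i})$ with $i<N_e-1$ lie to the right of $10\e$.
\end{itemize}

To arrange this, first represent the floors by points. The two bottom floors are represented by $0$ and the two top floors by $3$. Place the other points in the correct order, in the interior of $J_a\cup J_b$ and within $\frac1{200}$ of the relevant endpoints. Let the distances between consecutive points near an endpoint be distinct powers of $\frac1{1000}$. Then between any two distinct points there is a gap longer than half their distance. Now choose $\e$ and then $s$ small, use (D1) for the bottom and top floors, and thicken the other points to intervals. For the bottom pair and the top pair, (D4) holds with equality.

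Since $F$ permutes $J_a,J_b$ as $R$ permutes $I_a,I_b$, the intervals $F(D_{e,i})$, $i<N_e-1$, are ordered like the intervals $D_{e,i+1}$. So we can fix an increasing $C^\infty$ diffeomorphism $\Phi$ of $[-2,6]$ which is the identity on $\e[-2,6]$ and satisfies the middle relation in
\begin{equation}\label{tower}
\varphi_{e,0}(t)=\e t,\qquad \Phi F\varphi_{e,i}=\varphi_{e,i+1}\quad(i<N_e-1),\qquad \e^{-1}F\varphi_{e,N_e-1}=F
\end{equation}
on a neighborhood of $\hat J_e$. The other two relations restate (D1). Fix a finite union $\mathcal U$ of closed intervals which is a neighborhood of $\bigcup_{i<N_e-1}F(\hat D_{e,i})$, and on which $\Phi$ is locally affine and takes values in $(9\e,\frac92)$.

Let $K=K_a\cup K_b$, with $K_e\subset J_e$, be the Cantor set defined by $K=\bigcup_{e,i}\varphi_{e,i}(K_e)$. Note that $\e K\subset K$. The next lemma says that one cannot travel far along $K$ in small steps.

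\begin{lemma}\label{chain}
If $t_0,\dots,t_l\in K^d$ and $|t_{j+1}-t_j|\le h$ for all $j$, then $|t_l-t_0|\le2h+6d$.
\end{lemma}
\begin{proof}
Between two points $x<x'$ of $K$ there is a gap of $K$ of length at least $(x'-x)/2$. This is (D4) if they lie in different intervals $D_{e,i}$. If they lie in the same one, apply $\varphi_{e,i}^{-1}$ and repeat.

Now move each $t_j$ to a nearest point $x_j\in K$. Every gap between $x_0$ and $x_l$ is crossed in a single step, so its length is at most $h+2d$. Thus $|x_l-x_0|\le2h+4d$.
\end{proof}

\subsection{The linearized induction}
Let $\mathcal V$ be the four-dimensional space of functions on $\hat J$ that are affine on $\hat J_a$ and on $\hat J_b$. Let $\|v\|$ be the maximum of $|v|$ on $\{0,1,3,4\}$. Both $|v|$ and $|v'|$ are at most $2\|v\|$ on $\hat J$. Define $\LL:\mathcal V\to\mathcal V$ by
$$(\LL v)(t)=\sum_{i=0}^{N_e-1}\frac{v(\varphi_{e,i}(t))}{s_{e,i}},\qquad t\in\hat J_e.$$

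\begin{lemma}\label{hyperbolic}
The operator $\LL$ has no eigenvalue of modulus $1$.
\end{lemma}
\begin{proof}
The locally constant functions form an invariant subspace. Let $v$ be such a function, and choose $e$ with $|v|=\|v\|$ on $J_e$. The test floors of the tower $e$ lie in $J_e$, so $\|\LL v\|\ge(10/s-N/\e)\|v\|\ge2\|v\|$. The quotient space is parametrized by the two slopes, and there $\LL$ acts by the matrix $B$.
\end{proof}

We write $v=v^-+v^+$ for the decomposition into the contracted and the expanded subspaces of $\LL$. Put $\theta=s/(8N)$, and fix $L$ such that
\begin{equation}\label{defL}
\|v^+\|\le\tfrac\theta4\|\LL^Lv^+\|\qquad\text{for all }v\in\mathcal V.
\end{equation}

\section{The vector field: definitions and properties}\label{Field}
\subsection{The gates}\label{gates}
In the plane let
$$\Omega=[-2,1]\times[-3,7],\qquad Q=[-2,-1]\times[-3,7],\qquad X_0(z)=(|z|^r,0).$$
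For a polynomial vector field $P$ of degree at most $k$, let $\|P\|$ be the largest modulus of its coefficients. If $P\ne0$, then $P(z)\cdot d<0$ for some interior point $z$ of $Q$ and some unit vector $d$. By compactness of the sphere $\|P\|=1$, there are interior points $z_1,\dots,z_q$ of $Q$, unit vectors $d_1,\dots,d_q$ and $c>0$ such that
$$\min_jP(z_j)\cdot d_j\le-2c\|P\|\qquad\text{for all }P.$$
After a small displacement and a decrease of $c$, the points $z_j$ are distinct.

Draw a smooth simple arc in $Q$ from the left side to the right side which passes through each $z_j$ in the direction $d_j$. Thickening it, we get a smooth embedding $\Theta$ of the box $\Pi=[0,1]\times[-2,6]$, with coordinates $(u,y)$, into $Q$ such that:
\begin{itemize}
\item $\Theta(0,y)=(-2,y)$, $\Theta(1,y)=(-1,\Phi(y))$, and no other point goes to $\partial Q$;
\item $\Theta_*\partial_u=X_0$ near $u=0$ and near $u=1$;
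\item there are $\frac14<u_1<\dots<u_q<\frac34$ and a small $\rho>0$ such that $\Theta(u,y)=z_j+(u-u_j)d_j+\rho y\,d_j^\perp$ near $u=u_j$.
\end{itemize}
The segments $\{u=u_j\}$ are the \emph{gates}. We take $\rho$ so small that for every $P$
\begin{equation}\label{gate}
\text{the $u$-component of $\Theta^*P$ is at most $-c\|P\|$ along some gate.}
\end{equation}

\subsection{Constants}
From now on the constants implied by $O(\cdot)$ depend only on the objects chosen so far and on the atlas of $M$. We will choose small numbers $w,\zeta,\eta,\kappa,\delta$, in this order, each small in terms of the earlier ones. The implied constants never depend on them. Some lemmas below have hypotheses of the form $O(\cdot)$, and they hold when $w$ is small in terms of the corresponding constants. We apply them with finitely many constants only.

\subsection{The plug}
The set of \emph{windows} is
$$W=\bigcup_{e,i}F\varphi_{e,i}(K_e^w).$$
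It is a finite union of closed intervals. By Lemma \ref{chain} each of them has length at most $6\e w\le w$. Choose $\zeta\le w^2$ such that every component of $[-1,5]\setminus W$ is longer than $10\zeta$. For $y\in[-2,6]\setminus W$, let $\bar y$ be the midpoint of the component of $[-2,6]\setminus W$ that contains $y$.

Choose smooth functions with the following properties.
\begin{itemize}
\item $\beta(y)\in[0,1]$ vanishes on $W^\zeta$ and equals $1$ outside $W^{2\zeta}$.
\item $\psi(u)$ equals $1$ near $0$ and $1$, and its only zeros are simple zeros at $\frac14$ and $\frac34$.
\item $\chi(u)$ vanishes near $0$ and $1$, is $\le0$ on $[0,\frac12]$, is $\ge0$ on $[\frac12,1]$, and does not vanish at $\frac14$ or $\frac34$.
\item $g(u)\in[\kappa,1]$ equals $\kappa$ at each $u_j$, and equals $1$ outside a subset of $(\frac14,\frac34)$ of measure at most $\kappa$.
\end{itemize}
The \emph{plug} is the smooth vector field
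$$V=(1-\beta(y))\,\big(g(u),0\big)+\beta(y)\,\big(\psi(u),\chi(u)(y-\bar y)\big)$$
on $\Pi$. It equals $\partial_u$ near $u=0$ and $u=1$.

\begin{lemma}\label{plug}
There is $\eta>0$, independent of $\kappa$ and $g$, such that the following holds for small $\kappa$. Let $E$ be a vector field on $\Pi$ with $\|E\|_{1,\alpha}\le\eta$. Consider the forward orbit of a point $(0,y)$, $y\in[-1,5]$, under $V+E$.
\begin{enumerate}
\item[(i)] Either the orbit stays in $\Pi$ forever, or it \emph{crosses} $\Pi$, that is, it reaches a point $(1,y^*)$. During a crossing its second coordinate stays in one component of $W^{3\zeta}$.
\item[(ii)] If the $u$-component of $E$ is less than $-\kappa$ along some gate, the orbit does not cross.
\item[(iii)] Suppose $\|E\|_{1,\alpha}\le\kappa/2$. Then $|y^*-y|\le3\zeta$ for every crossing orbit. Moreover, there is a map $\Psi$ on $[-1,5]$ with $\|\Psi-\mathrm{id}\|_{1,\alpha}=O(\kappa)$ such that $y^*=\Psi(y)$ for $y\in W$.
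\end{enumerate}
\end{lemma}
\begin{proof}
Let $Z$ be the compact set of points $(u,y)\in\Pi$ with $y\in[-1,5]$ and $\dist(y,W)\ge3\zeta$. If $(u,y)\in Z$ and $u\le\frac12$, its forward $V$-orbit converges to the hyperbolic sink $(\frac14,\bar y)$. If $u\ge\frac12$, its backward orbit converges to the hyperbolic source $(\frac34,\bar y)$. Near these half-orbits $\beta=1$, so $V$ does not depend on $g$ there. By compactness there is $\eta$ such that, for $V+E$, the forward half-orbits in question stay in $\Pi\cap\{u<1\}$ and the backward ones stay in $\Pi\cap\{u>0\}$.

An orbit that starts at $u=0$ can therefore meet $Z$ only at a point with $u\le\frac12$, and then it is trapped. If it does not meet $Z$, its second coordinate stays in one component of $W^{3\zeta}$. It cannot leave through $u=0$. This proves (i).

Since $\psi(u_j)<0$, the $u$-component of $V$ is at most $\kappa$ along each gate. This gives (ii).

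For (iii), write $E=(E^u,E^y)$ and let $\Psi$ be the transition map of the auxiliary field $(g(u),0)+E$. Its orbits solve
$$\frac{dy}{du}=G(u,y),\qquad G=\frac{E^y}{g+E^u},\qquad g+E^u\ge\frac\kappa2.$$
The norm $\|G(u,\cdot)\|_{1,\alpha}$ is $O(1)$ for all $u$, and it is $O(\kappa)$ where $g(u)=1$. Hence its integral over $[0,1]$ is $O(\kappa)$. By Gronwall's inequality $\|\Psi-\mathrm{id}\|_{1,\alpha}=O(\kappa)$. Also, $y$ varies by $O(\kappa)<\zeta$ along each auxiliary orbit.

The auxiliary field equals $V+E$ for $y\in W^\zeta$. So an orbit of $V+E$ whose second coordinate lies in $W$ at some moment is an auxiliary orbit during its whole crossing. Any other crossing orbit stays in one component of $W^{3\zeta}\setminus W$, which has length $3\zeta$.
\end{proof}

\subsection{Definition}
Define $X$ on $Q$ as any smooth field that equals $\Theta_*V$ on $\Theta(\Pi)$ and $X_0$ near $\partial Q$. On the disjoint rectangles $\e^nQ$, $n\ge1$, put $X(\e^nz)=\e^{nr}X(z)$. On the rest of a neighborhood of $\Omega$ put $X=X_0$. Then
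\begin{equation}\label{similar}
X(\e z)=\e^rX(z)\qquad(z\in\Omega).
\end{equation}
The field $X$ is smooth outside $0$, and $|z|^{j-r}|D^jX(z)|$ is bounded for each $j$. Hence $X$ is of class $C^{k,\alpha}$.

The \emph{sections of level} $n\ge0$ are
$$\Sigma_n^-=\e^n\big(\{-2\}\times[-1,5]\big),\qquad\Sigma_n^+=\e^n\big(\{1\}\times[-1,5]\big).$$
On each of them we use the rescaled coordinate $y\in[-1,5]$.

Attach to $\Omega$ two smooth flow boxes that lead from neighborhoods of $\hat J_a,\hat J_b\subset\Sigma_0^+$ to $\Sigma_0^-$, with transition map $F$. The result is a torus with one boundary component, and it embeds in every surface $M$ of Theorem \ref{surfaces}. Extend $X$ smoothly to the rest of $M$ in any way.

\begin{lemma}\label{recurrent}
The field $X$ has a nontrivially recurrent point $p$ in the interior of $\Sigma_0^-$.
\end{lemma}
\begin{proof}
Each $y\in K$ has an address: it lies in a unique $D_{e,i}$, the point $\varphi_{e,i}^{-1}(y)$ lies in a unique $D_{e',i'}$, and so on. Points of $[0,1)$ have addresses defined in the same way by the floors of $R$.

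Let $y\in K\subset\Sigma_0^+$. Suppose that the first $n$ entries of its address are top floors and the next entry $(e,i)$ is not. By \eqref{tower}, $F(y)=\e^nF\varphi_{e,i}(t)$, where $t\in K_e$ is given by the rest of the address. The field $V$ is horizontal on the windows, and $F(K)\subset W$. So the orbit crosses the plugs of levels $0,\dots,n$ and returns to $\Sigma_0^+$ at $\e^n\varphi_{e,i+1}(t)$. Thus the return map replaces $(e,i)$ by $(e,i+1)$ and the preceding entries by bottom floors.

The rotation $R$ acts on addresses by the same rule, and only $R^{-1}(0)$ has an address consisting of top floors. Take a point whose $R$-orbit avoids $0$, and the point $y\in K$ with the same address. By minimality of $R$, the addresses of the returns of $y$ begin with every admissible finite word infinitely often. So these returns accumulate on all of $K$. Take $p=F(y)$.
\end{proof}

\subsection{Perturbations}
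Let $Y=X+E$ with $\|E\|_{k,\alpha}\le\delta$. Let $P$ be the Taylor polynomial of $E$ of degree $k$ at $0$, and put
$$E_n(z)=\e^{-nr}E(\e^nz),\qquad P_n(z)=\e^{-nr}P(\e^nz).$$
By \eqref{similar}, the orbits of $Y$ in $\e^n\Omega$ are the rescaled orbits of $X+E_n$ in $\Omega$. Taylor's formula gives, uniformly in $n$,
\begin{equation}\label{Taylor}
\|E_n-P_n\|_{1,\alpha}=O(\delta)\ \text{ on }\Omega,\qquad \e^{-\alpha}\|P_n\|\le\|P_{n+1}\|\le\e^{-r}\|P_n\|.
\end{equation}

Fix $0<c_1<3/c$ such that $\|P\|\le c_1$ implies $\|\Theta^*P\|_{1,\alpha}\le\frac14$. Define
$$n_0=\min\{n:\|P_n\|>c_1\kappa\},\qquad n_*=\min\{n:\|P_n\|\ge3\kappa/c\}.$$
If $P=0$, both are infinite. Otherwise \eqref{Taylor} gives
\begin{equation}\label{delay}
n_0\le n_*\le n_0+L',
\end{equation}
where $L'$ depends only on $c,c_1,\e$ and $\alpha$. As we show next, the plugs work almost exactly before the level $n_0$, they work roughly from $n_0$ to $n_*$, and the plug of level $n_*$ is shut.

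Call a point of $W^{3\zeta}$ \emph{central} if it lies in $\e[-1,5]$, and \emph{lateral} otherwise.

\begin{proposition}\label{passage}
Let $\kappa$ and then $\delta$ be small enough, and let $n\le n_*$ be finite.
\begin{enumerate}
\item[(a)] Suppose that an orbit of $Y$ meets $\Sigma_n^-$ at $y$ and does not stay in $\e^n\Theta(\Pi)$ forever. Then $n<n_*$ and $y\in W^{3\zeta}$.

If $y$ is central, the next section met by the orbit is $\Sigma_{n+1}^-$, at the point $y/\e+O(w)$. If $y$ is lateral, it is $\Sigma_n^+$, at a point $\Phi(y)+O(w)$ that belongs to $K^{w/10}$. For $n<n_0$ both errors are $O(w^2)$.
\item[(b)] The transition from $\Sigma_{n+1}^+$ to $\Sigma_n^+$ is a map $H_n$ which is $O(w^2)$-close to $y\mapsto\e y$ in $C^{1,\alpha}$.
\item[(c)] For $n<n_0$ there are maps $G_n$ on $\e[-\frac34,\frac{19}4]$ and $\Phi_n$ on $\mathcal U$ that give the transitions in (a) exactly when $y\in W$. They are $O(w^2)$-close in $C^{1,\alpha}$ to $y\mapsto y/\e$ and to $\Phi$, respectively.
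\end{enumerate}
\end{proposition}
\begin{proof}
By \eqref{Taylor}, $\|E_n\|_{1,\alpha}=O(\kappa)$ for $n\le n_*$. So Lemma \ref{plug} applies to $\Theta^*E_n$. For $n<n_0$ we have $\|\Theta^*E_n\|_{1,\alpha}\le\kappa/2$, which is the hypothesis of part (iii). For $n=n_*$, by \eqref{gate} the $u$-component of $\Theta^*E_n$ is at most $-3\kappa+O(\delta)<-\kappa$ along some gate, so no orbit crosses.

A crossing orbit leaves $Q$ at the height $\Phi(y^*)$, where $y^*$ lies in the same component of $W^{3\zeta}$ as $y$. Hence $y^*-y=O(w)$, and $|y^*-y|\le3w^2$ if $n<n_0$. In the lateral case \eqref{tower} shows that $\Phi(y^*)$ is within $\e w+O(w^2)$ of $K$.

It remains to follow three families of orbits:
\begin{itemize}
\item central orbits, from $Q$ to $\e\Sigma_0^-$;
\item lateral orbits, from $Q$ to $\Sigma_0^+$, which pass above $\e\Omega$ because $\Phi>9\e$ on $\mathcal U$;
\item orbits from $\e\Sigma_0^+$ to $\Sigma_0^+$.
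\end{itemize}
For $X$ these are horizontal segments in a fixed compact set, near which $X=X_0$ is smooth and nonzero. For $X+E_n$ the transitions therefore change by $O(\kappa)$ in $C^{1,\alpha}$, and we may assume $\kappa\le w^2$. This proves (a) and (b). To get (c), compose the first two transitions with $\Phi\circ\Psi$.
\end{proof}

\section{The distortion estimates}\label{Distortion}
In this section we assume that $\|Y-X\|_{k,\alpha}\le\delta$ and that $Y$ has a closed orbit $\gamma$ meeting $\Sigma_0^-$.

\subsection{Inducing a closed orbit}
The orbit $\gamma$ cannot be trapped in a plug and cannot converge to $0$. By Proposition \ref{passage}, each visit to $\Sigma_0^-$ starts a sequence of visits to
$$\Sigma_0^-,\ \Sigma_1^-,\ \dots,\ \Sigma_j^-,\ \Sigma_j^+,\ \dots,\ \Sigma_1^+,\ \Sigma_0^+\qquad\text{with }j<n_*.$$
The coordinates on the sections $\Sigma_n^-$ lie in $W^{3\zeta}$. The coordinate on $\Sigma_j^+$ lies in $K^{w/10}$. Since $\e K\subset K$, part (b) shows that the same holds on the other sections $\Sigma_n^+$. In particular, after $\Sigma_0^+$ the orbit returns to $\Sigma_0^-$ through one of the two flow boxes. This accounts for all of $\gamma$.

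\begin{definition*}
An \emph{$n$-step} is an arc of $\gamma$ from a visit to $\Sigma_n^+$ to the next visit to $\Sigma_n^-$. We denote it by the coordinates $(y,y')\in K^{w/10}\times W^{3\zeta}$ of its ends. Let $\nu_n<\infty$ be the number of $n$-steps. For $v\in\mathcal V$ and $\xi>0$, we say that $\mathcal P_n(v,\xi)$ holds if $\nu_n>0$ and
$$|y'-F(y)-v(y)|\le\xi\qquad\text{for every $n$-step }(y,y').$$
\end{definition*}

Note that $\nu_n>0$ implies $n<n_*$.

\begin{lemma}\label{induce}
Suppose $\mathcal P_n(v,\xi)$ holds with $\|v\|+\xi=O(w)$. Assume that $\xi\ge w$, or that $\xi\ge w^2$ and $n<n_0$. Then $\mathcal P_{n+1}(\LL v,O(\xi))$ holds and $\nu_{n+1}\le\nu_n/2$.

More precisely, an $(n+1)$-step that starts at $t\in\hat J_e$ contains exactly $N_e$ $n$-steps $(y_i,y_i')$, $0\le i<N_e$. They satisfy $y_i=\varphi_{e,i}(t)+O(w)$ and $y_i'=F\varphi_{e,i}(t_i)$, where $t_{-1}=t$ and
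\begin{equation}\label{increments}
t_i=t_{i-1}+\frac{v(\varphi_{e,i}(t))}{s_{e,i}}+O(\xi).
\end{equation}
\end{lemma}
\begin{proof}
Under either assumption, the errors in Proposition \ref{passage}(a),(b) at level $n$ are $O(\xi)$.

Every $n$-step starts within $O(w)$ of some $D_{e,i}$, and so it ends within $O(w)$ of $F(D_{e,i})$. If $i<N_e-1$, its end is lateral by (D5), and the next $n$-step starts within $O(w)$ of $D_{e,i+1}$. If $i=N_e-1$, its end is central and $\gamma$ goes on to $\Sigma_{n+1}^-$. The second case occurs after at most $N$ steps, so $\nu_{n+1}>0$.

An $(n+1)$-step that starts at $t\in\hat J_e$ meets $\Sigma_n^+$ at $y_0=\varphi_{e,0}(t)+O(\xi)$. By the previous paragraph it climbs the tower $e$ and then ends. Since $N_e\ge2$, we get $\nu_{n+1}\le\nu_n/2$.

By \eqref{tower} we have $y_i=\varphi_{e,i}(t_{i-1})+O(\xi)$. As $F$ is locally a translation, this gives $t_i=t_{i-1}+v(y_i)/s_{e,i}+O(\xi)$. Moreover $y_i=\varphi_{e,i}(t)+O(w)$ and $|v'|=O(w)$, so replacing $y_i$ by $\varphi_{e,i}(t)$ costs $O(w^2)=O(\xi)$. This proves \eqref{increments}. The $(n+1)$-step ends at
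$$\e^{-1}y'_{N_e-1}+O(\xi)=F(t_{N_e-1})+O(\xi)=F(t)+(\LL v)(t)+O(\xi).\qedhere$$
\end{proof}

\subsection{The test lemma}
The operator $\LL$ can increase an error considerably. The following lemma, which is the central point of the proof, shows that the orbit falls into the hole before the error becomes large.

\begin{lemma}\label{test}
Suppose $n<n_0$ and $\mathcal P_n(v,O(w^2))$ holds with $\|v\|=O(w)$. Then $\|v\|\le w$.
\end{lemma}
\begin{proof}
Choose $e$ and an endpoint $x$ of $J_e$ with $|v(x)|=\|v\|$. Apply Lemma \ref{induce} at level $n$, and then at level $n+1$ with $\xi=w$. We obtain an $(n+2)$-step. Each tower has floors in both $I_a$ and $I_b$, so this step contains an $(n+1)$-step that starts at some $t\in\hat J_e$. Consider the numbers $t_i$ of the latter. Since $y_i'\in W^{3\zeta}$ and $y_i'$ is within $O(w)$ of $F(D_{e,i})$, we have
$$\dist(t_i,K)\le w+O(w^2).$$

The tower $e$ has five test floors near $x$. Let $i_1$ and $i_5$ be the first and the last of their indices. No other test floor has its index between them. Put $T=\|v\|/s$.

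For each of the five floors, $\varphi_{e,i}(t)$ is within $\frac1{50}$ of $x$ by (D3). So the main term of the increment \eqref{increments} differs from $v(x)/s$ by at most $0.04\,T$. The absolute values of the main terms of the other increments with $i_1\le i\le i_5$ add up to at most $2N\|v\|/\e\le0.02\,T$. Therefore
$$|t_{i_5}-t_{i_1-1}|\ge4.78\,T-O(w^2),$$
while $|t_i-t_{i-1}|\le1.04\,T+O(w^2)$ for $i_1\le i\le i_5$. Lemma \ref{chain} gives
$$4.78\,T\le2.08\,T+6w+O(w^2).$$
Thus $T\le3w$ and $\|v\|\le3sw\le w$.
\end{proof}

\subsection{Uniform control of the distortion}
The constant in the error term of Lemma \ref{induce} grows with every application. To prevent this we keep track of the exact transition maps. Choose a norm $\|\cdot\|_-$ on the contracted subspace of $\LL$ for which $\LL$ is a strict contraction.

\begin{definition*}
Given constants $A_1,A_2,A_3$, we call the level $n$ \emph{controlled} if $\nu_n>0$ and there is a $C^{1,\alpha}$ map $F_n:\hat J\to\mathbb R$ with $F_n'>0$ such that $y'=F_n(y)$ for all $n$-steps, and
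$$[\log F_n']_\alpha\le A_1w^2,\qquad\|v_n^-\|_-\le A_2w^2,\qquad\|v_n\|\le A_3w.$$
Here $v_n\in\mathcal V$ agrees with $F_n-F$ at the points $0,1,3,4$.
\end{definition*}

At a controlled level the mean slope of $F_n$ on $J_e$ is $1+O(w)$, and $\log F_n'$ varies by $O(w^2)$ on $\hat J_e$. Hence
\begin{equation}\label{affine}
\|F_n-F-v_n\|_{C^1}=O(w^2),
\end{equation}
with a constant that depends on $A_1$ only.

\begin{proposition}\label{control}
There are constants $A_1,A_2,A_3$ such that, for small $w$, the level $0$ is controlled, and the level $n+1$ is controlled whenever the level $n$ is controlled and $n+L<n_0$.
\end{proposition}
\begin{proof}
The map $F_0$ is the transition through the two flow boxes. It tends to $F$ in $C^{1,\alpha}$ as $\delta\to0$, so the level $0$ is controlled for small $\delta$. Suppose now that the level $n$ is controlled and $n+L<n_0$.

We first improve the bound on $v_n$. By \eqref{affine}, $\mathcal P_n(v_n,O(w^2))$ holds. Apply Lemmas \ref{test} and \ref{induce} alternately at the levels $n,\dots,n+L$. For $0\le j\le L$ we obtain $\mathcal P_{n+j}(\LL^jv_n,O(w^2))$ and $\|\LL^jv_n\|\le w$. Since $v_n^-=O(w^2)$, it follows that $\|\LL^Lv_n^+\|\le2w$. By \eqref{defL}, $\|v_n^+\|\le\theta w/2$, and so
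\begin{equation}\label{small}
\|v_n\|\le\theta w.
\end{equation}

Next we show that $\gamma$ meets $\Sigma_n^-$ only inside the windows. Take an $(n+1)$-step that starts at $t\in\hat J_e$. Then $t\in K_e^{w/10}$. By \eqref{increments} and \eqref{small},
$$\dist(t_i,K_e)\le\frac w{10}+\frac{2N\theta w}s+O(w^2)=\frac w{10}+\frac w4+O(w^2)\le w.$$
Thus $y_i'\in W$ for all $i$. By Proposition \ref{passage}(b),(c), the step ends at $F_{n+1}(t)$, where
$$F_{n+1}=G_n\circ F_n\circ(\Phi_n\circ F_n)^{N_e-1}\circ H_n\qquad\text{on }\hat J_e.$$

Each factor is $O(w)$-close in $C^1$ to the corresponding affine map in \eqref{tower}. So the composition is defined on all of $\hat J_e$. For small $w$, the derivative of every initial part of it is at most twice its unperturbed value. In particular, the part that precedes any occurrence of $F_n$ has derivative at most $2\e$. The chain rule and (D2) give
$$[\log F_{n+1}']_\alpha\le N(2\e)^\alpha[\log F_n']_\alpha+C_0w^2\le\big(\tfrac12A_1+C_0\big)w^2.$$
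The term $C_0w^2$ comes from $G_n$, $\Phi_n$ and $H_n$, and $C_0$ does not depend on $A_1,A_2,A_3$. We take $A_1=2C_0$.

Finally, the computation in Lemma \ref{induce} uses only the approximate formulas for the factors, so it applies to this composition at every $t\in J_e$. Together with \eqref{affine} and \eqref{small} it gives
$$v_{n+1}=\LL v_n+O(w^2),$$
with a constant independent of $A_2$ and $A_3$. Since $\LL$ strictly contracts $\|\cdot\|_-$, the bound on $v_n^-$ is reproduced if $A_2$ is large enough. By \eqref{small} we may take $A_3=\|\LL\|\theta+1$.
\end{proof}

\section{The proofs of the theorems}\label{Proofs}
\subsection{Surfaces}
\begin{proof}[Proof of Theorem \ref{surfaces}]
Let $X$ be the field of Section \ref{Field} and $p$ the point of Lemma \ref{recurrent}. For small $\delta$, every $Y$-orbit that meets a fixed small neighborhood $U$ of $p$ meets $\Sigma_0^-$. Suppose that such an orbit is closed.

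If $n_0=\infty$, all levels are controlled by Proposition \ref{control}. By \eqref{affine} and Lemma \ref{induce} we get $0<\nu_{n+1}\le\nu_n/2$ for all $n$. This is impossible, since $\nu_0$ is finite.

If $n_0<\infty$, the level $n=\max(0,n_0-L)$ is controlled. Hence $\mathcal P_n(0,\xi)$ holds with $w\le\xi=O(w)$. By \eqref{delay} we have $n_*-n\le L+L'$, and this bound does not depend on $w$. So we may apply Lemma \ref{induce} $n_*-n$ times, and we get $\nu_{n_*}>0$. But the closed orbit cannot meet $\Sigma_{n_*}^-$, by Proposition \ref{passage}(a). This contradiction completes the proof.
\end{proof}

\subsection{Higher dimensions}
We make the torus normally attracting. Its persistence is classical \cite{HPS}; we include the argument because we need the H\"older norm to be small.

\begin{proof}[Proof of Theorem \ref{higher}]
A manifold of dimension $d+2\ge3$ contains a copy of $\mathbb T^2\times\mathbb D$, where $\mathbb D$ is the closed unit ball of $\mathbb R^d$. Let $X$, $p$ and $U$ be given by Theorem \ref{surfaces} for $\mathbb T^2$. On $\mathbb T^2\times\mathbb D$ take the field $(X(z),-\mu x)$ with $\mu$ large, and extend it to a $C^{k,\alpha}$ field on the manifold. The point $(p,0)$ is nontrivially recurrent.

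Consider a perturbation $(X+E_1,-\mu x+E_2)$ with $\|E_i\|_{k,\alpha}\le\delta'\le1$. For small $\delta'$ the set $\mathbb T^2\times\mathbb D$ is forward invariant. Let $\mathcal H$ be the set of maps $h:\mathbb T^2\to\mathbb R^d$ with $\|h\|_{k,\alpha}\le\frac12$. It is complete in the $C^0$ metric. For $h\in\mathcal H$ let $f_h^\tau$ be the flow of the field $X_h=X+E_1(\cdot,h(\cdot))$.

By Gronwall's inequality there is a constant $C$, independent of $\mu$, $h$ and $E$, with the following two properties. Composition with $f_h^\tau$ multiplies $C^{k,\alpha}$ norms by at most $Ce^{C|\tau|}$. The $C^0$ distance between $f_h^\tau$ and $f_{h'}^\tau$ is at most $Ce^{C|\tau|}\|h-h'\|_{C^0}$. Take $\mu=C+1$ and put
$$(\Gamma h)(z)=\int_{-\infty}^0e^{\mu\tau}E_2\big(f_h^\tau z,h(f_h^\tau z)\big)\,d\tau.$$
Then $\|\Gamma h\|_{k,\alpha}\le C'\delta'$ and $\|\Gamma h-\Gamma h'\|_{C^0}\le C'\delta'\|h-h'\|_{C^0}$, where $C'$ does not depend on $E$. So for small $\delta'$ the map $\Gamma$ has a fixed point $h$, and $\|h\|_{k,\alpha}\le C'\delta'$.

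By the variation of constants formula, the graph of $h$ is invariant. Along any orbit in $\mathbb T^2\times\mathbb D$, the difference $\Delta=x-h(z)$ satisfies $|\dot\Delta+\mu\Delta|\le C''\delta'|\Delta|$ for a constant $C''$, so it tends to $0$. Hence a closed orbit that meets $U\times\mathbb D$ lies on the graph of $h$. It projects to a closed orbit of $X_h$ that meets $U$. But $\|X_h-X\|_{k,\alpha}\le\delta$ for small $\delta'$, so this contradicts Theorem \ref{surfaces}.
\end{proof}

\end{document}
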